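# On the vertical components of the Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\ell(p)$ be the least degree of a zero-dimensional scheme in characteristic $p$ which cannot be lifted to characteristic zero. We prove that $\ell(p)\le(\log p)^{3/7+o(1)}$, by means of Gorenstein schemes, and that equality holds for almost every prime. It follows that, for $N\ge d-1$, both $\mathcal Hilb_d(\mathbb P^N_{\mathbb Z})$ and its Gorenstein locus have vertical components over $\exp(d^{7/3+o(1)})$ primes.

*Keywords:* Hilbert scheme, lifting to characteristic zero, Artinian Gorenstein algebra. *MSC:* 14C05, 13D10, 13H10.

## 1. Introduction and notation

Let $\mathcal Hilb_d(\mathbb P^N_{\mathbb Z})$ be the Hilbert scheme of $d$ points over the integers. Each of its irreducible components is either *horizontal*, i.e. it dominates $\operatorname{spec}(\mathbb Z)$, or *vertical*, i.e. it lies over a single prime. Vertical components exist exactly when some finite scheme fails to lift to characteristic zero. Whether this can happen was asked by R. Hartshorne (see [Ha], p. 148).

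The first candidate was the algebra
$$\mathbb F_p[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ x_1x_2+x_3x_4+x_5x_6)$$
of P. Berthelot and A. Ogus [B–O], whose degree is at least $p^3$. It does not lift to $\mathbb Z/p^2$ (see [Zd]), but A. Langer proved in [La] that for $p=2$ it does lift to characteristic zero. For recent examples of modules of finite length with no lifting to $\mathbb Z/p^2$, see [DC].

Hartshorne's question was settled by J. Jelisiejew, who proved in [Je] that vertical components occur over every prime. His proof goes through Murphy's law for projective surfaces (see [Va] and [Er]) and through truncations in sufficiently high degree. Explicit examples are given for $p=2,3,5$.

This leaves open the problem of the degree in which vertical components appear. Let $\ell(p)$ be the least degree of a non-liftable finite algebra over a field of characteristic $p$, and let $\ell^G(p)\ge\ell(p)$ be the same number for Gorenstein algebras. For $p\ge5$ one has $\ell(p)\ge9$ by [C–E–V–V] and $\ell^G(p)\ge14$ by [C–J–N]. Moreover $\ell(p)\to\infty$, because Hilbert schemes are noetherian. We know of no estimate for the rate of growth in the literature. Our main results are the following two theorems, proved in Section 5.

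**Theorem A.** *There is a constant $C$ with the following property. For every sufficiently large prime $p$ there is a local Gorenstein $\mathbb F_p$-algebra $A$ of degree at most*
$$(\log p)^{3/7}\exp\big(C\sqrt{\log\log p}\,\big)$$
*such that $p=0$ in every noetherian local ring over which $A$ has a lifting.*

**Theorem B.** *There is a constant $C$ such that, for each $d\ge2$,*
$$\sum_{\ell(p)\le d}\log p\ \le\ \exp\big(Cd^{7/3}\log^3d\big).$$

Together they determine the exponent.

**Corollary C.** *Outside a set of primes having $x^{o(1)}$ elements up to $x$, both $\ell(p)$ and $\ell^G(p)$ are $(\log p)^{3/7+o(1)}$. If $N\ge d-1$, the number of primes over which $\mathcal Hilb_d(\mathbb P^N_{\mathbb Z})$ has a vertical component is $\exp(d^{7/3+o(1)})$, and the same holds for its Gorenstein locus.*

Theorem B rests on a structure result proved in Section 2: associativity becomes a linear condition once about $d^{7/3}$ parameters are fixed. The principle that a few elements govern most of a multiplication table goes back to C. Sims [Si], and was applied to commutative algebras by B. Poonen [Po].

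For Theorem A we show in Section 3 that a graded lifting problem can be transferred to a Gorenstein algebra, multiplying the degree only by a constant. This step follows the strategy of [Je], but the construction used there multiplies the degree by a factor growing with the number of variables. In Section 4 we store the binary digits of $p$ in a graded algebra, combining von Staudt's constructions over matrix rings (see [K–P–Y]) with Behrend's spheres [Be]. The use of progression-free sets to isolate individual products is familiar from [C–W].

### Notation

Algebras over a field $k$ are commutative, associative and unital. The *degree* $\deg(A)$ of a finite algebra is its dimension.

Let $R$ be a noetherian local ring whose residue field $K$ contains $k$. A *lifting* of $A$ over $R$ is a finite free $R$-algebra $\widetilde A$ with $\widetilde A\otimes_RK\cong A\otimes_kK$. It is *graded* if $\widetilde A$ and this isomorphism are graded. We call $A$ *liftable* if it has a lifting over a noetherian local domain of characteristic zero.

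By [EGA], $0_{\mathrm{III}}$ (10.3.1), a noetherian local ring has a flat noetherian local extension inducing any prescribed extension of its residue field. Factoring out a minimal prime, we can therefore enlarge at will the residue field of a local domain of characteristic zero. Since embeddings of finite schemes lift, $\operatorname{spec}(A)\subseteq\mathbb P^N_k$ lies on a horizontal component of the Hilbert scheme if and only if $A$ is liftable. If $A$ is not liftable, neither is $A\times k$, because idempotents lift over complete rings.

If $A=S/I$ with $S$ a polynomial ring, and $M$ is an $A$-module, then
$$T^1(A,M)=\operatorname{coker}\big(\operatorname{Der}_k(S,M)\to\operatorname{Hom}_S(I,M)\big).$$
This space classifies commutative square-zero extensions of $A$ by $M$. Hence it is also the space of symmetric bilinear maps $f\colon A\times A\to M$ satisfying
$$af(b,c)-f(ab,c)+f(a,bc)-f(a,b)c=0,$$
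modulo the coboundaries $ag(b)-g(ab)+g(a)b$. We set $T^1(A):=T^1(A,A)$ and recall that
$$T^1(A\otimes B)=\big(T^1(A)\otimes B\big)\oplus\big(A\otimes T^1(B)\big).\tag{1.1}$$

If $f$ is bilinear, $f(X,Y)$ is the span of its values on $X\times Y$. The sum of the entries of $\alpha\in\mathbb Z^r$ is $|\alpha|$. The *norm* of an integer polynomial is the sum of the absolute values of its coefficients. All implied constants are absolute.

## 2. The equations of associativity

In this section $k$ is algebraically closed. The proof of the first lemma is a second order version of the perturbation argument of [Fl].

**Lemma 2.1.** *Let $f\colon U\times V\to Q$ be a bilinear map of finite-dimensional spaces, and let $a,b$ be positive integers with $ab>\dim Q$. There are subspaces $X,U'\subseteq U$ and $Y,V'\subseteq V$, with $\dim X\le a$ and $\dim Y\le b$, such that $W:=f(X,Y)$ satisfies*
$$f(U',V')\subseteq W,\qquad b\dim(U/U')\le\dim W,\qquad a\dim(V/V')\le\dim W.$$

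*Proof.* Choose linear maps $x\colon k^a\to U$ and $y\colon k^b\to V$ such that $F:=f\circ(x\otimes y)$ has maximal rank. Let $X,Y,W$ be the images of $x,y,F$. The kernel of $F$ is non-zero. Let $X_0\subseteq k^a$ and $Y_0\subseteq k^b$ be the smallest subspaces with $\ker F\subseteq X_0\otimes Y_0$. Then $\dim W\ge ab-\dim X_0\dim Y_0$, whence
$$b\operatorname{codim}X_0\le\dim W,\qquad a\operatorname{codim}Y_0\le\dim W.\tag{2.1.1}$$

For any other pair of maps $x',y'$, the rank of
$$f\circ\big((x+\sigma x')\otimes(y+\tau y')\big)=F+\sigma F_1+\tau F_2+\sigma\tau F_{12}$$
is at most $\dim W$. Thus the Schur complement of the invertible block of $F$ vanishes identically in $\sigma,\tau$. Let $\Psi$ be a section of $F$ on $W$, extended by zero on a complement of $W$. The coefficients of $\sigma$, $\tau$ and $\sigma\tau$ give, for $z\in\ker F$,
$$F_1z\in W,\qquad F_2z\in W,\qquad F_{12}z\equiv F_1\Psi F_2z+F_2\Psi F_1z\pmod W.\tag{2.1.2}$$

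Take $x'=\xi(\cdot)u$ and $y'=\eta(\cdot)v$, where $\xi,\eta$ are linear forms, $u\in U$ and $v\in V$. The contractions of the elements of $\ker F$ span $X_0$ and $Y_0$. Hence the first two relations yield
$$f(U,y(Y_0))\subseteq W,\qquad f(x(X_0),V)\subseteq W.$$
Now fix $z,\xi,\eta$ with $(\xi\otimes\eta)(z)=1$. The third relation becomes
$$f(u,v)\equiv f\big(u,y(\beta(v))\big)+f\big(x(\alpha(u)),v\big)\pmod W,$$
where $\alpha(u):=(1\otimes\eta)\Psi F_1z$ and $\beta(v):=(\xi\otimes1)\Psi F_2z$ are linear. By (2.1.1), the subspaces $U':=\alpha^{-1}(X_0)$ and $V':=\beta^{-1}(Y_0)$ have the required properties. ∎

**Lemma 2.2.** *Let $A$ be an algebra of degree $d$, let $ab>d$, and set $\kappa:=\lfloor\log_{3/2}d\rfloor+1$. There are subspaces $X\subseteq U\subseteq A$ and $Y\subseteq V\subseteq A$ such that*
$$XY=UV,\quad \operatorname{codim}U\le a,\quad\operatorname{codim}V\le b,\quad\dim X\le\kappa a,\quad\dim Y\le\kappa b.$$

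*Proof.* Choose $U,V$ minimizing $\dim UV+b\operatorname{codim}U+a\operatorname{codim}V$. The minimum is at most $d$, which gives the bounds on the codimensions.

Start from $X=Y=0$ and apply Lemma 2.1 to the multiplication $U\times V\to Q:=UV/XY$. We obtain $\dim U'V'\le\dim UV-\dim Q+\dim W$. By minimality,
$$\dim Q-\dim W\le b\dim(U/U')+a\dim(V/V')\le2\dim W.$$
Thus, by adding at most $a$ vectors to $X$ and $b$ vectors to $Y$, we multiply $\dim Q$ by at most $2/3$. After $\kappa$ steps $Q=0$. ∎

**Proposition 2.3.** *For each $d\ge2$ there are an integer $n=O(d^{7/3}\log^2d)$ and a linear system $E(z)\beta=e(z)$ in $d^3$ unknowns, whose coefficients are polynomials in $\mathbb Z[z_1,\dots,z_n]$ of degree $O(1)$ and norm $d^{O(1)}$, with the following properties.*

1. *Each solution $(z,\beta)$ over a ring $R$ defines an algebra structure on $R^d$, compatibly with base change.*
2. *Each algebra of degree $d$ over an algebraically closed field arises in this way.*

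*Proof.* Let $A$ be an algebra structure on $k^d$. Apply Lemma 2.2 with $a=\lceil d^{1/3}\rceil$ and $b=\lceil d^{2/3}\rceil+1$, and set $M:=UV=XY$. Choose projections $P_U,P_V,P_M$ onto $U,V,M$, and write $u':=u-P_Uu$ and $u'':=u-P_Vu$.

Choose families $(x_i)$, $(\bar x_i)$, $(y_j)$, $(\bar y_j)$, of lengths $\kappa a$, $a$, $\kappa b$, $b$, which span $X$, $\ker P_U$, $Y$, $\ker P_V$ respectively. Choose also linear forms $\xi_i,\eta_j,\sigma_{ij}$ with
$$u'=\sum\xi_i(u)\bar x_i,\qquad u''=\sum\eta_j(u)\bar y_j,\qquad P_Mu=\sum\sigma_{ij}(u)x_iy_j.$$
Let $z$ be the list of the coordinates of:

- the unit of $A$ and all the objects just chosen;
- the operators of multiplication by the $x_i$ and the $\bar x_i$;
- the products of any two among the $y_j$ and the $\bar y_j$.

Its length is $n=O(\kappa^2abd+\kappa ad^2+\kappa^2b^2d)=O(d^{7/3}\log^2d)$.

Define
$$\mu_0(u,v):=u'\cdot P_Vv+(v'')'\cdot P_Vu+u''v'',\qquad \nu(w,v):=(P_Mw)\,v.$$
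Then
$$uv-\mu_0(u,v)=P_Uu\cdot P_Vv+P_U(v'')\cdot P_Vu\in M.\tag{2.3.1}$$
Since $x_i\cdot P_Vv\in M$, we also have
$$(x_iy_j)v=x_i(y_jv'')+\sum_{r,s}\sigma_{rs}(x_i\cdot P_Vv)\,x_r(y_jy_s).$$
These formulas express the coordinates of $\mu_0$ and $\nu$ as integer polynomials in $z$. The polynomials depend only on $d$, and they have degree $O(1)$ and norm $d^{O(1)}$. We use them to define $\mu_0$ and $\nu$ for arbitrary $z\in R^n$.

Let $\beta\colon R^d\times R^d\to R^d$ be an unknown bilinear map and set $\mu:=\mu_0+P_M\beta$. Consider the equations
$$\mu(u,v)=\mu(v,u),\qquad\mu(1,v)=v,\qquad\mu(P_Mw,v)=\nu(w,v),$$
$$\mu(\mu_0(u,v),w)+\nu(\beta(u,v),w)=\mu(\mu_0(w,v),u)+\nu(\beta(w,v),u).$$
They are all of degree at most one in $\beta$. In view of the third one, the last reads $\mu(\mu(u,v),w)=\mu(\mu(w,v),u)$, which is associativity. This proves (1). By (2.3.1), the algebra $A$ is obtained from the solution $\beta(u,v)=uv-\mu_0(u,v)$, which proves (2). ∎

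We will also need a consequence of the arithmetic Bézout theorem. Let $h$ be the Faltings height of cycles in $\mathbb P^n_{\mathbb Z}$ with respect to the Fubini–Study metric. We use the following facts (see [B–G–S], Sections 3.1–3.3).

- Effective cycles have non-negative height, and $h(\mathbb P^n_{\mathbb Z})=\frac12\sum_{i=1}^n\sum_{j=1}^i1/j\le n^2$.
- If $Z$ is integral and lies over $p$, then $h(Z)=\deg(Z)\log p$.
- If a form $F$ of degree $D$ does not vanish on the integral subscheme $Z$, then
$$h(\operatorname{div}F|_Z)=D\,h(Z)+\int_{Z(\mathbb C)}\log\|F\|,$$
where the measure has total mass $\deg(Z_{\mathbb Q})$.

**Lemma 2.4.** *Let $\mathcal Z\subseteq\mathbb A^n_{\mathbb Z}$ be defined by polynomials of degree at most $D\ge1$ and norm at most $e^H$, $H\ge0$. The sum of $\log p$ over the primes carrying a vertical component of $\mathcal Z$ is at most $D^{n+1}(n^2+(n+1)H)$.*

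*Proof.* Homogenize the polynomials to degree $D$. For an integral $Z\subseteq\mathbb P^n_{\mathbb Z}$ of Krull dimension $r$, set
$$w(Z):=D^r\big(h(Z)+rH\deg(Z_{\mathbb Q})\big).$$
Suppose that one of our forms $F$ does not vanish on $Z$. Since $\|F\|\le e^H$, the components $Z_i$ of $Z\cap\{F=0\}$ satisfy
$$\sum h(Z_i)\le Dh(Z)+H\deg(Z_{\mathbb Q}),\qquad \sum\deg(Z_{i,\mathbb Q})\le D\deg(Z_{\mathbb Q}).$$
Hence $\sum w(Z_i)\le w(Z)$.

Start from $\mathbb P^n_{\mathbb Z}$ and repeat this replacement as long as possible. We obtain integral subschemes of total weight at most $w(\mathbb P^n_{\mathbb Z})$, among which are the closures of all the components of $\mathcal Z$. Each one lying over $p$ has weight at least $\log p$. ∎

## 3. From graded algebras to Gorenstein algebras

In this section and the next, $R$ is an Artinian local ring with maximal ideal $\mathfrak M$. All our constructions commute with extensions of $k$, so in the proofs we assume $R/\mathfrak M=k$.

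The first lemma is an infinitesimal form of the retractions used in [Je].

**Lemma 3.1.** *Let $A$ be a finite algebra graded by a lattice $\Lambda$, and let $\pi\colon\Lambda\to\Lambda'$ and $\lambda\colon\Lambda\to\mathbb Z$ be homomorphisms of lattices. Assume that $\lambda(\gamma)>0$ for each non-zero $\gamma\in\ker\pi$ with $T^1(A)_\gamma\ne0$. If $A$ has a $\Lambda'$-graded lifting over $R$, then it has a $\Lambda$-graded one.*

*Proof.* Lift a $\Lambda$-homogeneous basis of $A$ to a $\Lambda'$-homogeneous basis of the lifting. In this basis the multiplication decomposes as $\sum_{\gamma\in\ker\pi}\mu_\gamma$, with $\mu_\gamma\equiv0$ modulo $\mathfrak M$ for $\gamma\ne0$. Let $\Gamma$ be the monoid $\{0\}\cup\{\lambda>0\}$.

Suppose that $\mu_\gamma\equiv0$ modulo $\mathfrak M^i$ for all $\gamma\notin\Gamma$, where $i\ge1$. If $\alpha+\beta\notin\Gamma$, then one of $\alpha,\beta$ is not in $\Gamma$. So any composite of $\mu_\alpha$ and $\mu_\beta$ vanishes modulo $\mathfrak M^{i+1}$, unless $\alpha=0$ or $\beta=0$. Associativity then says that each $\mu_\gamma$ with $\gamma\notin\Gamma$ is a cocycle of $A$ with coefficients in $\mathfrak M^i/\mathfrak M^{i+1}$.

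By hypothesis it is the coboundary of a map $g_\gamma$ of degree $\gamma$. The change of basis $1+\sum g_\gamma$ preserves the $\Lambda'$-grading and makes all these $\mu_\gamma$ vanish modulo $\mathfrak M^{i+1}$.

By induction we may assume $\mu_\gamma=0$ for $\gamma\notin\Gamma$. Two elements of $\Gamma$ have sum zero only if both vanish, so $\mu_0$ is associative. It has a unit, because multiplication by a lifting of $1$ is bijective. Thus $\mu_0$ is a $\Lambda$-graded lifting. ∎

Let $V:=\langle a_1,a_2\rangle$, $V':=\langle b_1,b_2\rangle$, $q:=a_1b_1+a_2b_2$, and
$$G:=k[a_1,a_2,b_1,b_2]/(V^2,V'^2,q).$$
This algebra has Hilbert function $(1,4,3)$ and socle $G_2$. The following fact is well known (see [I–E] and [C–E–V–V]). We include a proof valid in every characteristic.

**Lemma 3.2.** *$T^1(G)$ vanishes in negative degrees.*

*Proof.* Let $\varphi$ be a homomorphism from the ideal of $G$ to $G$. For $v\in V$ we have
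$$a_1\varphi(a_2v)=a_2\varphi(a_1v),\qquad v\varphi(q)=b_1\varphi(a_1v)+b_2\varphi(a_2v),$$
and similarly for $V'$. In degree $-2$ these relations give $\varphi=0$.

In degree $-1$, subtract a derivation so that $\varphi(q)=0$. Write $\varphi(vw)=f(v,w)+f'(v,w)\in V\oplus V'$ for $v,w\in V$. The relations give linear forms $c,c'$ on $V$ with
$$f'(a_2,v)=c'(v)b_1,\qquad f'(a_1,v)=-c'(v)b_2,\qquad f(a_i,v)=c(v)a_i.$$
The symmetry of $f$ and $f'$ forces $c=c'=0$. The same argument applies to $V'$. ∎

We denote by $\epsilon_1,\dots,\epsilon_5$ the standard basis of $\mathbb Z^5$.

**Proposition 3.3.** *Let $\operatorname{char}(k)\ne2$. Let $B$ be a finite $\mathbb N^5$-graded algebra, generated in total degree $1$ and zero in total degrees greater than $3$. There is a local Gorenstein algebra $A$, with $\deg(A)=O(\deg(B))$, such that $B$ has a graded lifting over $R$ whenever $A$ has a lifting over $R$.*

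*Proof.* We proceed in three steps.

### 3.3.1. The algebra $D$

Let $Q$ be the tensor product of twenty copies of $G$, four of them being generated in degree $\epsilon_\tau$ for each $\tau$. Set $D:=B\otimes Q$.

The $\mathbb Z^5$-grading of $D$ is induced by the finer grading by pairs $(\beta,\gamma)$ of a degree in $B$ and a degree in $Q$. By (1.1) and Lemma 3.2, every degree of $T^1(D)$ has $\gamma\in\mathbb N^5$. Apply Lemma 3.1 with $\pi(\beta,\gamma)=\beta+\gamma$ and $\lambda=|\gamma|$, and take the part with $\gamma=0$. We find that a $\mathbb Z^5$-graded lifting of $D$ yields one of $B$.

Let $E_\tau:=D_{\epsilon_\tau}$. The Koszul complex $\operatorname{Hom}(\wedge^\bullet E_\tau,D)$ has four tensor factors equal to $\operatorname{Hom}(\wedge^\bullet G_1,G)$, whose $H^0$ is $G_2$. By the Künneth formula:

**(a)** no non-zero element of $D$ of total degree less than $8$ is annihilated by $E_\tau$;

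**(b)** each Koszul $2$-cocycle $\wedge^2E_\tau\to D_\beta$ with $|\beta|<4$ is a coboundary.

Moreover $D=\operatorname{Sym}(\bigoplus E_\tau)/J$, where $J$ is generated in total degrees at most $4$.

### 3.3.2. A Segre product

Let $U_1,\dots,U_5$ be spaces of dimension $3$ with fixed bases. Let $P:=\operatorname{Sym}(\bigoplus U_\tau)$, with $U_\tau$ in degree $\epsilon_\tau$, and set
$$A_0:=\bigoplus_\alpha D_\alpha\otimes P_\alpha.$$
This algebra is generated in total degree $1$ and vanishes above $t:=43$. Hence $\deg(A_0)=O(\deg(B))$. The monomials of $P$ give it a $\mathbb Z^{15}$-grading. We claim that
$$T^1(A_0)_\gamma=0\quad\text{if }\gamma\in\mathbb Z^{15},\ \gamma\ne0,\ |\gamma|\le0.\tag{3.3.2.1}$$

Write $A_0=S/I$ with $S:=\operatorname{Sym}(\bigoplus E_\tau\otimes U_\tau)$. Let $\varphi\colon I\to A_0$ have such a degree $\gamma$, and let $\delta\in\mathbb Z^5$ be the induced degree. The ideal $I$ contains the minors
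$$[e,e';u,u']:=(e\otimes u)(e'\otimes u')-(e\otimes u')(e'\otimes u),\qquad e,e'\in E_\tau,\quad u,u'\in U_\tau.$$
Fix $\tau$. On these minors $\varphi$ defines an element
$$\varphi_\tau\in\operatorname{Hom}(\wedge^2E_\tau,D_\beta)\otimes\operatorname{Hom}(\wedge^2U_\tau,P_\beta),\qquad\beta:=2\epsilon_\tau+\delta,\quad|\beta|\le2.$$
Let $d_E$ and $d_U$ be the Koszul differentials on the two factors. Expanding determinants with a repeated column or row, we get in $S$
$$\sum_{\rm cyc}(e_1\otimes u)[e_2,e_3;u,u']=0,\qquad\sum_{\rm cyc}(e\otimes u_1)[e,e';u_2,u_3]=0.$$

Since $P$ is a domain, the first identity gives $d_E\varphi_\tau=0$. The second gives $e\,\psi(e,e')=0$ for $\psi:=d_U\varphi_\tau$. Then $e_0e_1\psi(e_2,e')$ is symmetric in $e_0,e_1$ and skew-symmetric in $e_1,e_2$. As $\operatorname{char}(k)\neq2$, it vanishes. Applying (a) twice, we obtain $\psi=0$.

Thus $\varphi_\tau$ lies in the tensor product of the two spaces of $2$-cocycles. Both consist of coboundaries, by (b) and because $\dim U_\tau=3$. So $\varphi_\tau=d_Ed_U\theta_\tau$ for a linear map
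$$\theta_\tau\colon E_\tau\otimes U_\tau\to D_{\beta-\epsilon_\tau}\otimes P_{\beta-\epsilon_\tau}.$$
The maps $\theta_\tau$ define a derivation $S\to A_0$ whose values on the minors are exactly the $d_Ed_U\theta_\tau$. Subtracting its component of degree $\gamma$, we may assume that $\varphi$ vanishes on all the minors.

The quotient of $S$ by the minors is $\bigoplus_\alpha\operatorname{Sym}(\bigoplus E_\tau)_\alpha\otimes P_\alpha$. The image of $I$ in it is generated by the elements $g\otimes M$, where $g\in J_\alpha$, $|\alpha|\le4$, and $M\in P_\alpha$ is a monomial. Fix $g$ and write
$$\varphi(g\otimes M)=c_M\otimes Mu^\gamma,\qquad c_M\in D_{\alpha+\delta}.$$
Here $u^\gamma$ is the Laurent monomial of degree $\gamma$, and $c_M=0$ if $Mu^\gamma\notin P$.

Suppose that $uM=u'M'$ for two variables $u,u'\in U_\tau$. Then $(e\otimes u)(g\otimes M)=(e\otimes u')(g\otimes M')$ for all $e\in E_\tau$, so $c_M=c_{M'}$ by (a). Such exchanges connect all the monomials of $P_\alpha$, hence $c_M$ does not depend on $M$. But $\gamma$ has a negative entry, and some $M$ does not involve the corresponding variable. Therefore $\varphi=0$, and (3.3.2.1) is proved.

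By Lemma 3.1 with $\pi=0$ and $\lambda=|\gamma|$, a lifting of $A_0$ yields a $\mathbb Z^{15}$-graded one. Keep only the degrees of the monomials in the first variables of $U_1,\dots,U_5$. The result is a graded lifting of $D$.

### 3.3.3. A trivial extension

Let $\omega_0$ and $\omega_G$ be the $k$-duals of $A_0$ and $G$, shifted so as to lie in total degrees $[0,t]$ and $[0,2]$. Set $c:=4t+10$ and
$$A_1:=A_0\otimes G^{\otimes c},\qquad\omega:=\omega_0\otimes\omega_G^{\otimes c},\qquad A:=A_1\oplus\omega,\quad\omega^2=0.$$
Since $\omega$ is the canonical module of $A_1$, the local algebra $A$ is Gorenstein. Its degree is $O(\deg(B))$.

The module $\omega_G$ is generated in degree $0$. A non-zero map $\omega_G\to G$ of degree at most $0$ would be surjective, hence bijective, which is impossible because $G$ is not Gorenstein. It follows that $\operatorname{Hom}(\omega_G,G)$ and $\operatorname{Hom}(\omega_G\otimes_G\omega_G,G)$ lie in positive degrees.

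The bar complex shows that $\operatorname{Ext}^1(\omega_G,G)$ lies in degrees at least $-4$. Likewise, the three analogous modules for $A_0$ lie in degrees at least $-2t$. By the Künneth formula,
$$\operatorname{Hom}(\omega,A_1),\quad\operatorname{Hom}(\omega\otimes_{A_1}\omega,A_1),\quad\operatorname{Ext}^1(\omega,A_1)\tag{3.3.3.1}$$
lie in total degrees at least $c-2t-5=2t+5$.

Grade $A$ by the triples $(i,j,\varepsilon)$. Here $i$ comes from $A_0$ and $\omega_0$, $j$ comes from the other factors, and $\varepsilon$ is $0$ on $A_1$ and $1$ on $\omega$. Put $\lambda:=i+j+(t+2)\varepsilon$. Let $f$ be a cocycle of non-zero degree $(i,j,\varepsilon)$ which is not a coboundary. Then $-2\le\varepsilon\le1$, and we check that $\lambda>0$ in each case.

- If $\varepsilon=1$, then $f$ gives a non-zero class in $T^1(A_1,\omega)$. The ideal of $A_1$ is generated in degrees at most $t+1$, so $i+j\ge-t-1$.
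- If $\varepsilon=0$, then $f$ restricts to a non-zero class in $T^1(A_1)$. Indeed, otherwise we could assume $f=0$ on $A_1\times A_1$, and $f$ would define a class in $\operatorname{Ext}^1(\omega,\omega)=0$. Hence $i,j\ge0$ by (1.1), Lemma 3.2 and (3.3.2.1).
- If $\varepsilon=-1$, then the restriction of $f$ to $A_1\times\omega$ defines a class in $\operatorname{Ext}^1(\omega,A_1)$. If this class vanishes, $f$ is cohomologous to a non-zero $A_1$-bilinear map $\omega\times\omega\to\omega$, i.e. to an element of $\operatorname{Hom}(\omega,A_1)$. In both cases $i+j\ge2t+5$.
- If $\varepsilon=-2$, then $f$ is an $A_1$-bilinear map $\omega\times\omega\to A_1$. Again $i+j\ge2t+5$.

By Lemma 3.1, a lifting of $A$ yields a $\mathbb Z^3$-graded one. Its part with $j=\varepsilon=0$ is a lifting of $A_0$. Together with the first two steps, this completes the proof. ∎

## 4. Graded algebras which lift only in characteristic $p$

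A *system of size $n$* consists of at most $n$ non-commuting unknowns, together with the symbols $0$ and $1$, and at most $n$ equations $ab+c=e$ among them. Introducing new unknowns, we may use sums, differences and products at a cost of $O(1)$ each.

For a prime $p$, let $L$ be the number of its binary digits. Let $h$ be the least positive integer such that $m:=2^{h^2}$ satisfies $m^{7/3}\ge L$. For large $p$ we have
$$h=O(\sqrt{\log L}),\qquad m\le4^hL^{3/7},\qquad m^2\le L\le m^{7/3},\qquad h4^h<p.\tag{4.1}$$

**Proposition 4.2.** *For large $p$ there are a system of size at most $2^{O(h)}m^{1/3}$ and a solution of it in $M_m(\mathbb F_p)$ which lifts to $M_m(R)$ only if $p=0$ in $R$.*

*Proof.* Index rows and columns by $0,\dots,m-1$. Let $q:=2^h$, and let $v(i)\in\{0,\dots,q-1\}^h$ be the vector of the digits of $i$ in base $q$. Set
$$\rho(i,j):=\|v(i)-v(j)\|^2<hq^2,\qquad S_r:=\{(i,j)\mid\rho(i,j)=r\}.$$
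Let $I$ be the set of the $m/4^h$ indices all of whose digits lie in $[q/4,q/2)$. By the pigeonhole principle there is $r<hq^2/16$ such that $\Omega:=S_r\cap I^2$ satisfies
$$|\Omega|\ge m^2/(h\,64^h).$$

*The constants.* Identify $k^m$ with $(k^2)^{\otimes h^2}$ by means of binary digits. Take unknowns $e_\nu,f_\nu$, for $0\le\nu<h^2$, subject to
$$e_\nu^2=f_\nu^2=0,\qquad e_\nu f_\nu+f_\nu e_\nu=1,$$
and require those with different indices to commute. These $O(h^4)$ equations present the ring $M_2(\mathbb Z)^{\otimes h^2}=M_m(\mathbb Z)$. We choose the standard solution. Each lifting of it becomes standard after conjugation by a matrix congruent to $1$, and we always make this normalization.

The following matrices are obtained from the $e_\nu,f_\nu$ by $O(h^4)$ ring operations:

- the diagonal matrix $\Delta_\nu$ of the $\nu$-th binary digits;
- the diagonal matrices $D_1,\dots,D_h$ of the digits in base $q$;
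- the coordinate projection $\Pi$ onto $I$;
- the matrix $J=\prod(1+e_\nu+f_\nu)$, all of whose entries are $1$;
- $\Theta=\operatorname{diag}(2^i)=\prod\big(1+(2^{2^\nu}-1)\Delta_\nu\big)$ and $\Theta^m$.

For $s\in\{r,4r\}$, the operator
$$\Phi_s(X):=\sum_{\iota=1}^h[D_\iota,[D_\iota,X]]-sX$$
multiplies the entry $X_{ij}$ by $\rho(i,j)-s$. By (4.1), this integer is either zero or a unit of $R$. So the equation $\Phi_s(X)=0$ says that $X$ *is supported on* $S_s$. The equation $X=\Phi_s(X^*)$, with $X^*$ a new unknown, says that $X$ *vanishes on* $S_s$. Each condition costs $O(h)$ equations.

*The digits of $p$.* The integers $i+mj$ with $(i,j)\in\Omega$ are distinct and form a set $\Gamma\subseteq[0,m^2)$. The positions of the non-zero binary digits of $2^{m^2}p$ lie in $[m^2,2L)$. Each of them belongs to exactly $|\Omega|$ of the translates $n+\Gamma$ with $0\le n<2L$.

Hence some translate covers a fraction at least $|\Omega|/2L$ of any given set of positions. Choosing greedily, we cover all of them with
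$$T\le1+(2L/|\Omega|)\log L\le2^{O(h)}m^{1/3}$$
translates. Assigning each position to one translate, we get
$$2^{m^2}p=\sum_{t=1}^T2^{n_t}\sum_{(i,j)\in\Omega}x^t_{ij}\,2^{i+mj},\qquad x^t_{ij}\in\{0,1\},\quad0\le n_t<2L.\tag{4.2.1}$$

*The system.* Add unknowns $E$ and $X_t,X'_t$, for $1\le t\le T$, with the following conditions:

1. $E$, $X_t$ and $X'_t$ are supported on $S_r$, and $E-J$ vanishes on $S_r$;
2. $X_tX'_t$ and $X_tE+EX'_t-E^2$ vanish on $S_{4r}$;
3. $\sum_t2^{n_t}J\,\Theta\,\Pi X_t\Pi\,\Theta^mJ=0$.

Each $2^{n_t}$ costs $O(\log L)=O(h^2)$ operations. The size is thus $O(h^4+Th^2)$, as required.

Condition (1) makes $E$ the characteristic matrix of $S_r$. If $(i,j),(j,l)\in S_r$ and $(i,l)\in S_{4r}$, then equality holds in the triangle inequality, so $v(j)$ is the midpoint of $v(i)$ and $v(l)$. Therefore, given (1), condition (2) is equivalent to
$$(X_t)_{ij}(X'_t)_{jl}=0,\qquad(X_t)_{ij}+(X'_t)_{jl}=1\tag{4.2.2}$$
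for all $(i,j)\in S_r$ and $l$ with $v(l)=2v(j)-v(i)$. Condition (3) says that
$$\sum_t2^{n_t}\sum_{(i,j)\in\Omega}(X_t)_{ij}\,2^{i+mj}=0.\tag{4.2.3}$$

Over $\mathbb F_p$, let $X_t$ have the entries $x^t_{ij}$ on $\Omega$ and zero elsewhere. In (4.2.2) the pair $(j,l)$ determines $i$, so we can define $X'_t$ by (4.2.2), setting its remaining entries equal to zero. By (4.2.1) this is a solution.

Consider a lifting of it. For each $(i,j)\in\Omega$, the entries of $2v(j)-v(i)$ lie in $[0,q)$, so (4.2.2) applies. It shows that $(X_t)_{ij}$ is an idempotent of the local ring $R$, hence equal to $x^t_{ij}$. Then (4.2.1) and (4.2.3) give $2^{m^2}p=0$ in $R$, and $p$ is odd. ∎

A *configuration* consists of a finite set $\mathcal P$ of points, a finite set $\mathcal L$ of lines, and an incidence relation between them. A *realization of rank $m$* is a family of $3m\times m$ matrices $y_a$, $a\in\mathcal P$, and of $m\times3m$ matrices $x_l$, $l\in\mathcal L$, such that $x_ly_a=0$ whenever $a$ lies on $l$. Over a field we also require that the $x_l$ have rank $m$ and that the images of the $y_a$ span $k^{3m}$.

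The next lemma is the form of von Staudt's construction that we need.

**Lemma 4.3.** *Given a system of size $n$ and a solution in $M_m(k)$, there are a configuration with $O(n)$ points and lines and a realization of rank $m$ over $k$ such that the solution lifts to $R$ whenever the realization does.*

*Proof.* Points and lines are formal symbols. We realize them by evaluating the following block columns and rows at the given solution:
$$(a,b)\mapsto(a,b,1)^{\rm t},\qquad(a)\mapsto(1,a,0)^{\rm t},\qquad(\infty)\mapsto(0,1,0)^{\rm t},$$
$$[a,c]\mapsto(a,-1,c),\qquad[a]\mapsto(1,0,-a),\qquad[\infty]\mapsto(0,0,1).$$
We take $(\infty)$ and $[\infty]$. For each symbol $a$ of the system, including $0$ and $1$, we take $(a,a)$, $(0,a)$, $(1,a)$, $(a)$, $[a]$, $[0,a]$ and $[a,0]$. For each equation $ab+c=e$ we take $(b,e)$ and $[a,c]$. Among these we declare the incidences
$$(\infty)\in[a],[\infty];\qquad(a)\in[\infty],[a,c];\qquad(a,b)\in[a],[0,b];\qquad(0,c)\in[a,c];\tag{4.3.1}$$
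$$(1,a)\in[a,0];\qquad(a,a)\in[1,0];\qquad(b,e)\in[a,c]\ \text{ for each equation }ab+c=e.\tag{4.3.2}$$

Take a lifting of the realization. We may change the basis of $R^{3m}$, multiply the points on the right and multiply the lines on the left, by matrices congruent to $1$. In this way we make $(0)$, $(\infty)$, $(0,0)$ and $(1,1)$ standard, and we normalize the block $\pm1$ displayed in each of the six formulas above.

By (4.3.1) there are liftings $a',a'',a'''$ of the value of each symbol $a$ such that
$$[a]=(1,0,-a'),\quad(a,b)=(a',b'',1)^{\rm t},\quad(a)=(1,a''',0)^{\rm t},\quad[a,c]=(a''',-1,c'').$$
Moreover $0'=0''=0'''=0$ and $1'=1''=1$. The incidences (4.3.2) then give in turn $a'''=a''$, $a''=a'$ and $a'b'+c'=e'$. ∎

The next construction accounts for the exponent $3/7$: it fits about $m^{1/3}$ matrices of order $m$ into a commutative algebra of degree $O(m)$.

**Proposition 4.4.** *Consider a realization of rank $m=uv$ over $k$ of a configuration with at most $s\le|k|$ points and at most $s$ lines. There is an algebra $B$ as in Proposition 3.3, of degree $O(s^2u+sv+m)$, such that the realization lifts to $R$ whenever $B$ has a graded lifting over $R$.*

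*Proof.* All the degrees of $B$ are square-free, and we index its components by subsets of $\{1,\dots,5\}$. The generators are
$$B_1:=\bigoplus_{l\in\mathcal L}k\xi_l,\qquad B_2:=\bigoplus_{a\in\mathcal P}Y_a,\quad Y_a:=k^u,\qquad B_3:=k^v,$$
$$B_4:=\langle t_0,t_1\rangle,\qquad B_5:=\langle t'_0,t'_1\rangle.$$
Let $B_{12}$ be the quotient of $B_1\otimes B_2$ by the subspaces $\xi_l\otimes Y_a$ with $a$ on $l$. Set
$$B_{13}:=B_1\otimes B_3,\qquad B_{23}:=k^{3m},\qquad B_{123}:=k^m.$$
The product $Y_a\otimes B_3=k^m\to B_{23}$ is $y_a$, and multiplication by $\xi_l$ from $B_{23}$ to $B_{123}$ is $x_l$. The resulting map $B_1\otimes B_2\otimes B_3\to B_{123}$ factors through $B_{13}\otimes B_2$. By the incidence conditions it also factors through $B_{12}\otimes B_3$. This defines the other products with values in $B_{123}$.

Let $T$ act on $B_1$ by distinct scalars on the $\xi_l$, and let $T'$ act on $B_2$ by distinct scalars on the $Y_a$. Both induce operators on $B_{12}$. Set
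$$B_{14}:=B_1,\qquad B_{24}:=B_2\otimes B_4,\qquad B_{124}:=B_{12},$$
where $t_0$ and $t_1$ act on $B_1$ and on $B_{12}$ as $1$ and $T$. Symmetrically, set
$$B_{25}:=B_2,\qquad B_{15}:=B_1\otimes B_5,\qquad B_{125}:=B_{12},$$
where $t'_0$ and $t'_1$ act as $1$ and $T'$. All the other components of positive degree are zero. Each of the three trilinear maps factors through its three partial products, so $B$ is associative. Its degree is as stated.

Let $\widetilde B$ be a graded lifting, and lift $t_0,t_1,t'_0,t'_1$. Multiplication by $\tilde t_0$ gives isomorphisms $\widetilde B_1\to\widetilde B_{14}$ and $\widetilde B_{12}\to\widetilde B_{124}$. Hence $\widetilde T:=\tilde t_0^{-1}\tilde t_1$ acts on $\widetilde B_1$ and on $\widetilde B_{12}$, with $\widetilde T(xy)=(\widetilde Tx)y$. In the same way we get $\widetilde T'$, with $\widetilde T'(xy)=x(\widetilde T'y)$. These two operators commute on $\widetilde B_{12}=\widetilde B_1\widetilde B_2$.

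Decompose $\widetilde B_1=\bigoplus R\tilde\xi_l$ and $\widetilde B_2=\bigoplus\widetilde Y_a$ into generalized eigenspaces. Then $\tilde\xi_l\widetilde Y_a$ lies in the corresponding simultaneous generalized eigenspace of $\widetilde B_{12}$. This is a direct summand, and its reduction is zero when $a$ lies on $l$. In that case, therefore, $\tilde\xi_l\widetilde Y_a=0$.

Thus the products $\widetilde Y_a\otimes\widetilde B_3\to\widetilde B_{23}$ and the maps $\tilde\xi_l\colon\widetilde B_{23}\to\widetilde B_{123}$ form a lifting of the realization. ∎

## 5. The vertical components of $\mathcal Hilb_d(\mathbb P^N_{\mathbb Z})$

We can now prove the results stated in the introduction.

*Proof of Theorem A.* Apply Lemma 4.3 to the system of Proposition 4.2. We obtain a realization of rank $m$ over $\mathbb F_p$ with at most $s\le2^{O(h)}m^{1/3}$ points and lines. For large $p$ we have $s\le p$.

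Apply Proposition 4.4 with $u:=2^{\lfloor h^2/3\rfloor}$ and $v:=m/u$, and then Proposition 3.3. By (4.1), the resulting local Gorenstein algebra $A$ satisfies
$$\deg(A)=O(s^2u+sv+m)\le2^{O(h)}m\le(\log p)^{3/7}\exp\big(O(\sqrt{\log\log p})\big).$$

Suppose that $A$ has a lifting over a noetherian local ring $(R,\mathfrak M)$. Over each $R/\mathfrak M^i$ we obtain in turn a graded lifting of $B$, a lifting of the realization, and a lifting of the solution. Hence $p\in\bigcap_i\mathfrak M^i=0$. ∎

*Proof of Theorem B.* Take the system of Proposition 2.3. For $0\le r\le d^3$, let $\mathcal Z_r\subseteq\mathbb A^n_{\mathbb Z}$ be defined by the minors of order $r+1$ of the augmented matrix $(E\mid e)$. These minors have degree $O(d^3)$ and norm $\exp(O(d^3\log d))$.

Let $\ell(p)\le d$. Adding reduced points and extending the field, we find a non-liftable algebra $A$ of degree $d$ over an algebraically closed field $k$ of characteristic $p$. It comes from a solution $(z,\beta)$ over $k$. Let $r$ be the common rank of $E(z)$ and $(E(z)\mid e(z))$.

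We claim that $z$ lies on no horizontal component of $\mathcal Z_r$. Otherwise, take the local ring of such a component, with its reduced structure, and enlarge its residue field to $k$. We obtain a noetherian local domain $R$ of characteristic zero and a point $\tilde z\in\mathcal Z_r(R)$ lifting $z$.

Some minor of order $r$ of $E(\tilde z)$ is a unit, and all the minors of order $r+1$ of the augmented matrix vanish. So the system over $R$ is equivalent to $r$ of its equations, which express $r$ unknowns in terms of the others. Thus $\beta$ lifts to a solution over $R$. By Proposition 2.3 the algebra $A$ is liftable, a contradiction.

Hence some $\mathcal Z_r$ has a vertical component over $p$. Summing the bound of Lemma 2.4 over $r$, we get
$$\sum_{\ell(p)\le d}\log p\le\exp\big(O(n\log d)\big)=\exp\big(O(d^{7/3}\log^3d)\big).\qquad∎$$

*Proof of Corollary C.* The function $f(x):=(\log x)^{3/7}(\log\log x)^{-2}$ is eventually increasing, and $f(x)^{7/3}\log^3f(x)=o(\log x)$. By Theorem B, only $x^{o(1)}$ primes $p\le x$ satisfy $\ell(p)\le f(p)$. Together with Theorem A, this gives the first assertion.

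Fix $\varepsilon>0$ and let $d$ be large. By Theorem A, all the primes $p\le\exp(d^{7/3-\varepsilon})$, with a bounded number of exceptions, satisfy $\ell^G(p)\le d$. Adding reduced points, we get for each of them a non-liftable Gorenstein scheme of degree $d$. It embeds in $\mathbb P^N$ because $N\ge d-1$, and all the components through it are vertical. Chebyshev's estimate for the number of primes gives the lower bound in the second assertion, and Theorem B gives the upper bound. ∎

**Remark 5.1.** The constant in Proposition 3.3 is large, so Theorem A gives no new information on $\ell(p)$ for small primes. Moreover Theorem B bounds the number of primes with $\ell(p)\le d$ far more strongly than their size. For an individual prime it gives only $\ell(p)\ge(\log\log p)^{3/7-o(1)}$. We do not know the answer to the following question.

**Question 5.1.1.** Is there an infinite sequence of primes along which $\ell(p)=(\log p)^{o(1)}$?
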